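# Conformal invariance and non-Gaussianity of the critical long-range Ising chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the critical Ising model on $\mathbb Z$ with couplings $|x-y|^{-1-\alpha}$. For every $0<\alpha<1$, we prove that all spin correlations are asymptotically covariant under the full conformal group of the line. For $1/2<\alpha<1$, the range below the upper critical dimension, we prove that no scaling limit is Gaussian. In this range, every subsequential scaling limit is therefore an interacting, conformally invariant field. The proofs use neither a small parameter nor an exact solution.

## 1. Introduction

Fix $0<\alpha<1$ and put
$$s=\frac{1+\alpha}{2},\qquad \Delta=1-s=\frac{1-\alpha}{2},\qquad J(x)=|x|^{-2s}\mathbf 1_{x\ne0}.$$
The long-range Ising chain has formal weight $\exp\big(\beta\sum_{x<y}J(x-y)\sigma_x\sigma_y\big)$ on $\{\pm1\}^{\mathbb Z}$. It has a phase transition [Dy]. Throughout, $\beta=\beta_c$, and $\langle\cdot\rangle$ is the infinite-volume state with free boundary conditions. We write $G(x)=\langle\sigma_0\sigma_x\rangle$.

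### Previous results

Fisher, Ma and Nickel [FMN] predicted that long-range $O(n)$ models in dimension $d$ have a non-Gaussian critical point when $\alpha>d/2$. They also predicted that the spin keeps its mean-field dimension $(d-\alpha)/2$ in the long-range regime.

This critical point is expected to be a conformal field theory. Paulos, Rychkov, van Rees and Zan [PRRZ] argued for this to all orders in $\epsilon=2\alpha-d$. The chain has become a basic example of a conformal field theory without an exact solution, and recent work takes its conformal invariance as a starting point [BLMV, Zh, AM].

The best rigorous results I know are the following.

- For small $\epsilon$ and weak coupling, Lohmann, Slade and Wallace [LSW] proved the predicted decay of the two-point function, building on [Sl]. Non-Gaussian fixed points were constructed for small $\epsilon$ in [BMS] and, for a hierarchical model, in [ACG].
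- For the Ising chain, $G(x)\asymp|x|^{-2\Delta}$ for all $0<\alpha<1$, and scaling limits are Gaussian for $\alpha\le1/2$. See Aizenman and Fernández [AF] and Panis [Pa].
- For long-range percolation below the upper critical dimension with $\alpha<1$, Hutchcroft [Hu] proved hyperscaling. He also showed that the $k$-point functions agree *up to constants* with Möbius-covariant functions.

### New results

For even $n$ and distinct $x_1,\dots,x_n\in\mathbb R$, let
$$S_n^L(x_1,\dots,x_n)=L^{n\Delta}\big\langle\sigma_{\lfloor Lx_1\rfloor}\cdots\sigma_{\lfloor Lx_n\rfloor}\big\rangle .$$
A *scaling limit* is a family $(S_n)$ such that, along some sequence $L\to\infty$, each $S_n^L$ converges to $S_n$ locally uniformly off the diagonals. Every sequence has such a subsequence, and the limits are continuous and strictly positive (Lemma 3).

**Theorem 1 (conformal invariance).** *Let $0<\alpha<1$. Let $\gamma(x)=(ax+b)/(cx+d)$ have real coefficients with $ad-bc\neq0$. For every even $n$ and all distinct $x_1,\dots,x_n$ with $\gamma(x_i)\ne\infty$,*
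$$\lim_{L\to\infty}\frac{\langle\sigma_{\lfloor L\gamma(x_1)\rfloor}\cdots\sigma_{\lfloor L\gamma(x_n)\rfloor}\rangle}{\langle\sigma_{\lfloor Lx_1\rfloor}\cdots\sigma_{\lfloor Lx_n\rfloor}\rangle}=\prod_{i=1}^n|\gamma'(x_i)|^{-\Delta}.$$
*Equivalently, every scaling limit satisfies*
$$S_n(x_1,\dots,x_n)=\prod_i|\gamma'(x_i)|^{\Delta}\;S_n(\gamma(x_1),\dots,\gamma(x_n)).\tag{1.1}$$

**Theorem 2 (non-Gaussianity).** *Let $1/2<\alpha<1$ and $X_R=\sum_xe^{-|x|/R}\sigma_x$. There is $c>0$ such that*
$$3\langle X_R^2\rangle^2-\langle X_R^4\rangle\ge c\,\langle X_R^2\rangle^2\qquad\text{for all }R\ge1 .$$
*In every scaling limit, $S_4$ violates Wick's rule.*

As far as I know, neither theorem was known for any $\alpha\in(1/2,1)$. Scale invariance is a conclusion of Theorem 1, not a hypothesis. Together with [AF, Pa], Theorem 2 shows that the scaling limits are Gaussian exactly when $\alpha\le1/2$.

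I do not prove that different subsequences give the same scaling limit. Higher dimensions and other $O(n)$ models are not treated.

### Method

The kernel $J$ is reflection positive under inversion in any interval. Hence the partition function is an inner product of two vectors, one built from the inside of the interval and one from the outside. If these vectors are almost parallel, the model is almost invariant under the inversion.

Let $a(N)$ be the finite-size correction to the free energy of a ring of $N$ spins. An extremal inequality for deformed lattices bounds the angle between the two vectors by a second difference of $a$ (Sections 3 and 4). So $a$ is almost convex. At criticality it is also bounded below. It therefore converges, and the angle tends to zero.

The resulting approximate monotonicity of $a$ is a lattice counterpart of the $g$-theorem of physics [AL, FK], especially its form for line defects [CKR]. The use of inversions to identify extremisers follows Frank and Lieb [FL].

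Theorem 2 is proved independently in Section 6. It combines Hutchcroft's idea of varying the range of the interaction [Hu] with the Lee–Yang theorem and the monotonicity theorem of [CJN].

Constants $c,C>0$ may depend on $\alpha$ and on the order of the correlation function.

## 2. Standard tools

Consider a zero-field Ising model with weight $\exp(\sum_{\{x,y\}}K_{xy}\sigma_x\sigma_y)$, where $K_{xy}\ge0$. Write $\sigma_A=\prod_{x\in A}\sigma_x$. The following facts hold in finite volume and pass to free infinite-volume limits.

**(G) Griffiths' inequalities** (see [Gi]). Each $\langle\sigma_A\rangle$ is nonnegative and nondecreasing in every coupling. In particular the partition function is nondecreasing in every coupling.

**(N) The Gaussian inequality** [N1]. For even $n$,
$$\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle\le\sum_{j\ge2}\langle\sigma_{x_1}\sigma_{x_j}\rangle\Big\langle\prod_{i\ne1,j}\sigma_{x_i}\Big\rangle .$$
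Iterating bounds each correlation by its Wick sum. Applying the inequality twice gives, for even $|A|$,
$$0\le\frac{\partial\langle\sigma_A\rangle}{\partial K_{xy}}=\operatorname{Cov}(\sigma_A,\sigma_x\sigma_y)\le\sum_{a\ne b\in A}\langle\sigma_a\sigma_x\rangle\langle\sigma_b\sigma_y\rangle\langle\sigma_{A\setminus\{a,b\}}\rangle ,\tag{2.1}$$
where the sum is over ordered pairs.

**(SL) The Simon–Lieb inequality** ([Si]; see also [DT]). If $V$ is finite, $0\in V$ and $z\notin V$, then
$$\langle\sigma_0\sigma_z\rangle\le\sum_{x\in V,\,y\notin V}\langle\sigma_0\sigma_x\rangle K_{xy}\langle\sigma_y\sigma_z\rangle .$$

**(M) Monotonicity in the distance** [MM, He]. On $\mathbb Z$ or on a ring of even length, if the couplings are a nonincreasing function of distance, then so is the two-point function.

**(U) Signs and monotonicity of cumulants** [Sh, CJN]. For sites that need not be distinct, the signed joint cumulant $(-1)^{k-1}\kappa(\sigma_{x_1},\dots,\sigma_{x_{2k}})$ is nonnegative and nondecreasing in every coupling.

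**(LY) The Lee–Yang representation** [N2]. In finite volume, if $X=\sum f(x)\sigma_x$ with $f\ge0$, then $\langle e^{zX}\rangle=e^{bz^2}\prod_j(1+z^2/t_j^2)$ with $b\geq0$ and real $t_j$. Thus $\kappa_4(X)=-12\sum t_j^{-4}$ and $\kappa_6(X)=240\sum t_j^{-6}$, so
$$\kappa_6(X)\le6\,|\kappa_4(X)|^{3/2}.\tag{2.2}$$

The only property of the critical point we use is the known estimate
$$c(1+|x|)^{-2\Delta}\le G(x)\le C(1+|x|)^{-2\Delta}.\tag{2.3}$$
See [AF] and [Pa, Section 3]. The upper bound comes from the infrared bound [FILS] and (M). The lower bound comes from Simon's criterion for criticality, the upper bound and (M).

**Lemma 3.** *Every sequence $L\to\infty$ has a subsequence defining a scaling limit. Each $S_n$ is continuous, strictly positive, and invariant under translations and under $x\mapsto-x$.*

*Proof.* By (G), (N) and (2.3), the functions $S^L_n$ are locally bounded above and away from zero, uniformly in large $L$.

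The state is reflection positive through sites and through bonds [FILS]. So translation acts as an operator $0\le T\le1$ on the Osterwalder–Schrader space built from the spins at sites $x\ge0$.

Take integers $x_1<\dots<x_n$ with gaps at least $4\ell$, where $\ell\ge1$ is an integer. Let $k=x_{p+1}-x_p$. The correlation equals $(F\mid T^kF')$, where
$$F=\prod_{i\le p}\sigma_{x_p-x_i},\qquad F'=\prod_{i>p}\sigma_{x_i-x_{p+1}}.$$
Increasing $k$ by one changes it by at most
$$\|T^\ell F\|\,\|T^\ell F'\|\max_{0\le t\le1}t^{k-2\ell}(1-t)\le C\ell^{-n\Delta-1}.$$
Indeed, the two squared norms are correlations of $2p$ and $2(n-p)$ spins at mutual distances at least $2\ell$, so (N) and (2.3) apply. The Arzelà–Ascoli argument now gives convergent subsequences with continuous limits. The symmetries are inherited from the lattice. ∎

## 3. Ising models on polygons

### 3.1 Definitions

Write $[u,v]=\det(u,v)$ for $u,v\in\mathbb R^2$. From now on $N\ge4$ is even. An *$N$-gon* is a sequence $P=(v_i)_{i\in\mathbb Z}$ in $\mathbb R^2$ such that
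$$v_{i+N}=-v_i,\qquad[v_i,v_{i+1}]=1,\qquad\lambda_{ij}:=[v_i,v_j]>0\quad(i<j<i+N).$$
The argument of $v_i$ therefore increases strictly, by a total of $\pi$ over $N$ steps. With $c_i=\lambda_{i-1,i+1}>0$ we have
$$v_{i-1}+v_{i+1}=c_iv_i .\tag{3.1}$$
Define
$$Q(P)=\sum_{i=0}^{N-1}(c_i-2).$$
These polygons correspond to Coxeter's frieze patterns, and $Q$ is the discrete Schwarzian functional studied by Tabachnikov [Ta].

Place a spin $\sigma_i$, $i\in\mathbb Z/N$, at each midpoint $u_i=(v_i+v_{i+1})/2$, with couplings
$$K_{ij}=\beta\,|[u_i,u_j]|^{-2s}.$$
Let $Z(P)$ be the partition function. Both $Z$ and $Q$ are invariant under $SL_2(\mathbb R)$ and under shifts of the index.

To interpret this, take $u=w^{-1/2}(1,x)$ and $u'=w'^{-1/2}(1,x')$. Then $|[u,u']|^{-2s}=(ww')^s|x-x'|^{-2s}$. So a polygon describes a lattice on the projective line with variable spacing $w$, and $SL_2(\mathbb R)$ acts by Möbius maps.

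For $i<j<i+N$, the Plücker identity gives
$$\lambda_{ij}\lambda_{i+1,j+1}=1+\lambda_{i,j+1}\lambda_{i+1,j}\ge1 .\tag{3.2}$$
Consequently
$$4[u_i,u_j]=\lambda_{ij}+\lambda_{i+1,j+1}+\lambda_{i,j+1}+\lambda_{i+1,j}\ge2\sqrt{\lambda_{ij}\lambda_{i+1,j+1}}\ge2 .\tag{3.3}$$
In particular, $Z$ is bounded on the set of $N$-gons for each fixed $N$.

For $t\in\mathbb R$, let $P_{N,t}$ be the polygon
$$v_j=e^{(-1)^jt}\big(\sin\tfrac\pi N\big)^{-1/2}\big(\cos\tfrac{\pi j}N,\ \sin\tfrac{\pi j}N\big).$$
We call $P_N=P_{N,0}$ the *ring*. Write $Z_N$, $\langle\cdot\rangle_N$ and $G_N$ for its partition function, state and two-point function. Its midpoints have length $r_N$, where $r_N^2=\frac12\cot\frac\pi{2N}$. Its couplings are
$$K_{ij}=\beta\,\Big|r_N^2\sin\frac{\pi(i-j)}N\Big|^{-2s}.\tag{3.4}$$
In $P_{N,t}$ the numbers $c_j$ alternate between the values $2e^{\pm2t}\cos(\pi/N)$. Hence
$$Q(P_N)=O(1/N),\qquad Q(P_{N,t})-Q(P_N)=2N\cos\tfrac\pi N\,(\cosh2t-1)\ge2Nt^2 .\tag{3.5}$$

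### 3.2 Cutting and reflecting

Cut an $N$-gon $P$ at $v_0$ and $v_m$, where $2\le m\le N-2$. After applying an element of $SL_2(\mathbb R)$, we may assume that $v_0$ and $v_m$ are positive multiples of $(1,-1)$ and $(1,1)$.

Let $\theta(p,q)=(q,p)$. In the coordinate $x=q/p$ this is the inversion $x\mapsto1/x$. It has determinant $-1$, fixes $v_m$, and sends $v_0$ to $-v_0$. The lists
$$P^+:\ v_0,\dots,v_m,\theta v_{m-1},\dots,\theta v_0,\qquad\quad P^-:\ \theta v_N,\dots,\theta v_{m+1},v_m,\dots,v_N$$
extend antiperiodically to a $2m$-gon and a $2(N-m)$-gon.

The coefficients in (3.1) change only at the two cut vertices. At $v_m$ the new coefficients satisfy $c_m^\pm v_m=v_{m\mp1}+\theta v_{m\mp1}$. Since $[v_0,\theta v]=[v_0,v]$ for all $v$,
$$c_m^\pm=2\lambda_{0,m\mp1}/\lambda_{0,m},\qquad c_m^++c_m^-=2c_m .\tag{3.6}$$
The same computation applies at $v_0$. Therefore
$$Q(P^+)+Q(P^-)=2Q(P).\tag{3.7}$$

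Write $(1-z)^{-2s}=\sum_{n\ge0}b_nz^n$. All $b_n$ are positive. For $u=(p,q)$ with $|q|<p$, define
$$k(u)=\sqrt\beta\,p^{-2s}\big(\sqrt{b_n}\,(q/p)^n\big)_{n\ge0}\in\ell^2 .$$
Then
$$(k(u)\mid k(u'))=\beta(pp'-qq')^{-2s}=\beta[u,\theta u']^{-2s}.$$
The interaction between the two arcs of $P$ is therefore $(h_+\mid h_-)$, where
$$h_+=\sum_{0\le i<m}\sigma_i\,k(u_i),\qquad h_-=\sum_{m\le j<N}\sigma_j\,k(\theta u_j).$$

We use the symmetric Fock space over complex $\ell^2$, with inner products antilinear in the first argument. Its exponential vectors $E(h)$ satisfy $(E(h)\mid E(h'))=e^{(h\mid h')}$. They are linearly independent for distinct $h$.

Let $H_\pm$ be the sum of $K_{ij}\sigma_i\sigma_j$ over pairs within the corresponding arc. Put
$$\Psi_\pm=\sum e^{H_\pm}E(h_\pm),$$
where the sum runs over the spin configurations of that arc. Directly from the definitions,
$$Z(P)=(\Psi_+\mid\Psi_-),\qquad Z(P^\pm)=\|\Psi_\pm\|^2 .$$
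Define
$$\Gamma=\frac{\sqrt{Z(P^+)Z(P^-)}}{Z(P)} .$$

**Lemma 4.**

*(i) $\Gamma\ge1$. If $m=N/2$ and $\Gamma=1$, then $c_{m-1}=c_{m+1}$.*

*(ii) For real $g_1,g_2\in\ell^2$, let $X=(g_1\mid h_+-h_-)$ and $Y=(g_2\mid h_++h_-)$. In the Ising state on $P$,*
$$\langle e^X\rangle_P\le\Gamma e^{\|g_1\|^2/2},\tag{3.8}$$
$$\big|\langle e^{X+iY}\rangle_P-\langle e^{-X+iY}\rangle_P\big|\le2\Gamma\sqrt{2-2/\Gamma}\;e^{(\|g_1\|^2+\|g_2\|^2)/2}.\tag{3.9}$$

*Proof.* (i) The inequality is Cauchy–Schwarz. In case of equality, $\Psi_+$ and $\Psi_-$ are proportional. Their coefficients are positive, so $h_+$ and $h_-$ take the same set of values. In particular $\sum_ik(u_i)=\sum_j\pm k(\theta u_j)$ for some choice of signs.

Vectors $k(u)$ with distinct slopes $q/p$ are linearly independent, by Vandermonde's determinant. Hence the two sets of slopes agree, and so do the corresponding values of $p$. Ordering by slope gives $\theta u_i=u_{N-1-i}$.

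Since $\theta v_m=v_m$, induction gives $\theta v_{m-i}=v_{m+i}$ for $0\le i\le m$. Thus
$$c_{m+1}=[v_m,v_{m+2}]=[v_{m-2},v_m]=c_{m-1}.$$

(ii) Let $g=g_1+ig_2$. The Weyl operator, defined by $WE(h)=e^{-\|g\|^2/2-(g\mid h)}E(h+g)$, is unitary. Expanding gives
$$(\Psi_\pm\mid W\Psi_\mp)=Z(P)\,e^{-\|g\|^2/2}\langle e^{\pm X+iY}\rangle_P .$$
Taking $g_2=0$ gives (3.8). The unit vectors $\Psi_\pm/\|\Psi_\pm\|$ are at distance $\sqrt{2-2/\Gamma}$ from each other, which gives (3.9). ∎

### 3.3 The ring is almost extremal

**Proposition 5.** *For every $\mu>0$, the functional $\mathcal E=\log Z-\mu Q$ attains its maximum over all $N$-gons at some $P_{N,t}$.*

*Proof.* Normalise $v_0=(1,0)$ and $v_1=(0,1)$. Since $Z$ is bounded, $Q$ is bounded above along a maximising sequence. The $c_i$ are positive, so they are bounded. By (3.1), the vertices are bounded too.

Any limit point has $\lambda_{ij}\ge0$ for $i<j<i+N$, and then $\lambda_{ij}>0$ by (3.2). So a maximiser $P$ exists.

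Cut $P$ at two opposite vertices. Both $P^\pm$ are $N$-gons, and (3.7) gives
$$2\mathcal E(P)+2\log\Gamma=\mathcal E(P^+)+\mathcal E(P^-)\le2\mathcal E(P).$$
Thus $\Gamma=1$. This holds for every such cut, so Lemma 4(i) gives $c_{i+2}=c_i$ for all $i$.

By (3.1), the element of $SL_2(\mathbb R)$ sending $(v_0,v_1)$ to $(v_2,v_3)$ sends every $v_i$ to $v_{i+2}$. It has finite order, so after a change of coordinates in $SL_2(\mathbb R)$ it is a rotation. Its angle is $2\pi/N$, because the argument increases by $\pi$ in $N$ steps.

Now $|v_i|$ depends only on the parity of $i$. By (3.1), $v_i$ bisects the angle between its neighbours. Together with $[v_i,v_{i+1}]=1$, this shows that $P$ is a rotation of some $P_{N,t}$. ∎

It remains to control the parameter $t$. Put
$$\phi_N(t)=\log Z(P_{N,t}),\qquad\mu_N=\max\Big\{1,\ \sup_{t\ne0}\frac{\phi_N(t)-\phi_N(0)}{2Nt^2}\Big\}.$$
Write $\langle\cdot\rangle_{N,t}$ for the state on $P_{N,t}$, and $M=\sum_i\sigma_i$.

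**Lemma 6.** *The function $\phi_N$ is even and satisfies*
$$|\phi_N'(t)|\le CN,\qquad\phi_N''(t)\le C\langle M^2\rangle_{N,t}.$$
*In particular $\mu_N\le CN$. The density of $\langle\cdot\rangle_{N,t}$ with respect to $\langle\cdot\rangle_N$ is at most $e^{CN|t|}$.*

*Proof.* A rotation and a shift of the index send $P_{N,t}$ to $P_{N,-t}$, so $\phi_N$ is even.

For $i<j<i+N$, let $d_{ij}(t)=[u_i,u_j]$. The product $\lambda_{ij}\lambda_{i+1,j+1}$ does not depend on $t$. So (3.3) gives
$$d_{ij}(t)\ge\frac{\sin(\pi(j-i)/N)}{2\sin(\pi/N)} .$$
Hence $\sum_jK_{ij}(t)\le C$, uniformly in $t$ and $N$.

Each $d_{ij}$ is a nonnegative combination of $1$, $e^{2t}$ and $e^{-2t}$. Therefore $|K_{ij}'|+|K_{ij}''|\le CK_{ij}$. This proves the bounds on $\phi_N'$ and on the density. Finally, (2.1) gives
$$\phi_N''=\sum_{i<j}K_{ij}''\langle\sigma_i\sigma_j\rangle_{N,t}+\operatorname{Var}_{N,t}\Big(\sum_{i<j}K_{ij}'\sigma_i\sigma_j\Big)\le CN+C\sum_{i,j,k,l}K_{ij}K_{kl}\langle\sigma_i\sigma_k\rangle_{N,t}.$$
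This is at most $C\langle M^2\rangle_{N,t}$, since $\langle M^2\rangle_{N,t}\ge N$. The bound on $\mu_N$ follows from $M^2\le N^2$ and $\phi_N'(0)=0$. ∎

Take $\mu=\mu_N$ in Proposition 5. By (3.5), the value $t=0$ is optimal. Thus **every** $N$-gon satisfies
$$\log Z(P)\le\log Z_N+\mu_N\big(Q(P)-Q(P_N)\big).\tag{3.10}$$

## 4. Convergence of the finite-size free energy

Let $\mathfrak f$ be the pressure of the critical chain, that is, the limit of $|\Lambda|^{-1}\log Z_\Lambda$ over intervals $\Lambda$. Define
$$a(N)=\log Z_N-N\mathfrak f .$$

Identify the sites of the ring with $\Lambda=(-N/2,N/2]\cap\mathbb Z$. Let $D_{xy}=K_{xy}-\beta J(x-y)$ be the excess of the ring couplings (3.4) over those of the chain. We have $r_N^2\le N/\pi$ and $r_N^2=\frac N\pi(1+O(N^{-2}))$. It follows that
$$0\le D_{xy}\le\begin{cases}CN^{-2s},&|x-y|\le3N/4,\\ C(N-|x-y|)^{-2s},&|x-y|>3N/4,\end{cases}\qquad\quad\sum_{x,y\in\Lambda}D_{xy}\le CN^{2\Delta}.\tag{4.1}$$
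Since $2\Delta<1$, this gives $a(N)=o(N)$.

**Lemma 7.** *$a(N)\ge-C$.*

*Proof.* Let $J_r=(J-r^{-2s})_+$ with $r=N/2$. For $n\ge N$, let $Z_n^{(r)}$ be the partition function on $\mathbb Z/n$ with couplings $\beta J_r(\operatorname{dist}(i,j))$. By (G) and (3.4), $Z_N\ge Z_N^{(r)}$.

We claim that $Z_{2n}^{(r)}\le(Z_n^{(r)})^2$. Use Ginibre's variables $\xi_i^\pm=(\sigma_i\pm\sigma_{i+n})/\sqrt2$ for $0\le i<n$. The exponent defining $Z^{(r)}_{2n}$ is
$$\sum_{\{i,j\}\subset\mathbb Z/n}\beta J_r(\operatorname{dist}(i,j))\,\big(\xi_i^+\xi_j^++\varepsilon_{ij}\,\xi_i^-\xi_j^-\big)$$
for certain signs $\varepsilon_{ij}$. Taking all signs positive gives $(Z_n^{(r)})^2$. Every monomial in the $\xi_i^\pm$ has a nonnegative sum over spin configurations. Expanding the exponential proves the claim.

Iterating the claim gives $\log Z_N^{(r)}\ge N\mathfrak f_r$, where $\mathfrak f_r$ is the pressure for the couplings $\beta J_r$. Interpolating between $J_r$ and $J$, and using (G) and (2.3), we get
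$$\mathfrak f-\mathfrak f_r\le\beta\sum_{x\ge1}\min(x^{-2s},r^{-2s})\,G(x)\le C/r .$$
Hence $a(N)\ge-CN/r=-2C$. ∎

Let $\Gamma(N,m)$ be the value of $\Gamma$ for the ring cut at $v_0$ and $v_m$, where $2\le m\le N/2$. By (3.6), the new coefficients at the cut vertices are
$$2\cos\tfrac\pi N\mp2\sin\tfrac\pi N\cot\tfrac{\pi m}N=2+O(1/m).$$
All other coefficients equal $2+O(N^{-2})$. So $Q(P^\pm)=O(1/m)$. Applying (3.10) to $P^+$ and $P^-$ gives the central inequality:
$$0\le2\log\Gamma(N,m)\le a(2m)+a(2N-2m)-2a(N)+C\,\frac{\mu_{2m}+\mu_{2N-2m}}m .\tag{4.2}$$

We will improve the bound on $\mu_N$ by a bootstrap, which needs two lemmas.

**Lemma 8.** *Let $(\psi(n),e(n))$ be either $(-\log n,\,1)$ or $(n^{-\Delta},\,n^{-\Delta})$. Suppose that*
$$2a(n)\le a(n-k)+a(n+k)+C_1e(n)$$
*for all even $n\ge8$ and all even $k\in[0,n/2]$. Then there is $B>0$ such that, for all even $n\ge l\ge8$,*
$$a(n)+B\psi(n)\le a(l)+B\psi(l)+C_1e(l).$$

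*Proof.* The function $\psi$ is convex, and
$$\psi(n-k)+\psi(n+k)-2\psi(n)\ge c\,e(n)\qquad\text{for }n/4\le k\le n/2 .$$
Take $B>C_1/c$ and $\delta>0$. Since $a(n)=o(n)$, the function $F(n)=a(n)+B\psi(n)-\delta n$ attains its maximum over even $n\ge l$, say at $n_*$.

Suppose $n_*>2l$, and choose an even $k\in[n_*/4,n_*/2]$. Then $2F(n_*)<F(n_*-k)+F(n_*+k)$, which contradicts maximality.

So $n_*\le2l$, and we may take $k=n_*-l$. This gives $2F(n_*)\le F(l)+F(n_*)+C_1e(l)$. Hence $F(n)\le F(l)+C_1e(l)$ for all even $n\ge l$. Let $\delta\to0$. ∎

**Lemma 9.** *For large $N$ and all $t$,*
$$\langle M^2\rangle_{N,t}\le CN^{2s}\big(1+\log\Gamma(N,\lfloor N/3\rfloor)+N|t|\big).$$

*Proof.* Cut the ring at $v_0$ and $v_m$. Put $\omega=\pi m/(2N)$ and $\tau=\tan\omega$. In the coordinates of Section 3.2, the midpoints are
$$u_j=(p_j,q_j)=r_N\big(\tau^{1/2}\cos\varphi_j,\ \tau^{-1/2}\sin\varphi_j\big),\qquad\varphi_j=-\omega+\frac{\pi(j+1/2)}N .\tag{4.3}$$

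Take $m=\lfloor N/3\rfloor$ and $g_1=(1,0,0,\dots)$. Then $X=\sum_jw_j\sigma_j$, where $w_j=\sqrt\beta\,p_j^{-2s}$ on the first arc and $w_j=-\sqrt\beta\,q_j^{-2s}$ on the second.

Let $\bar w=N^{-1}\sum_jw_j$, which is a Riemann sum in $\varphi$. Substitute $\tan\varphi=\tau x$ on the first arc and $\cot\varphi=x/\tau$ on the second. We find
$$r_N^{2s}\,\bar w\longrightarrow\frac{2\sqrt\beta}\pi\int_0^1\Big[(\tau^{-1}+\tau x^2)^{-\Delta}-(\tau+\tau^{-1}x^2)^{-\Delta}\Big]dx,\qquad\tau=\frac1{\sqrt3}.$$
The integrand is strictly negative for $x<1$. Thus $|\bar w|\ge cN^{-s}$.

The average of $X$ over all rotations of the spin configuration is $\bar wM$. By Jensen's inequality, rotation invariance and (3.8),
$$\langle e^{z\bar wM}\rangle_N\le\langle e^{zX}\rangle_N\le\Gamma e^{z^2/2}\qquad(z\in\mathbb R).$$
By the density bound in Lemma 6, $\langle e^{z\bar wM}\rangle_{N,t}\le e^{B+z^2/2}$ with $B=\log\Gamma+CN|t|$. So the probability that $|\bar wM|>y$ is at most $2e^{B-y^2/2}$. Integrating in $y$ gives $\bar w^2\langle M^2\rangle_{N,t}\le C(1+B)$. ∎

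**Proposition 10.** *The sequence $a(N)$ converges to a finite limit. Moreover $\langle M^2\rangle_N\le CN^{2s}$, and*
$$\Gamma(N,m)\to1\qquad\text{whenever }m\le N/2\text{ and }m/N^{s}\to\infty.\tag{4.4}$$

*Proof.* *First pass.* We know that $\mu_N\le CN$. So (4.2), with $N=n$ and $2m=n-k$, gives the hypothesis of Lemma 8 with $e=1$. Hence $a(N)\le C\log N$. Lemma 7 and (4.2) then give
$$\log\Gamma(N,\lfloor N/3\rfloor)\le C\log N .$$

*Second pass.* For $|t|\le N^{-s}$, Lemma 9 now gives $\langle M^2\rangle_{N,t}\le CN^{2s+\Delta}=CN^{1+s}$. By Lemma 6,
$$\phi_N(t)-\phi_N(0)\le CN^{1+s}t^2$$
for these $t$. For $|t|>N^{-s}$, the same inequality follows from $|\phi_N'|\le CN$. Thus $\mu_N\le CN^s$.

Now (4.2) gives the hypothesis of Lemma 8 with $e(n)=n^{-\Delta}$. Therefore
$$a(n)\le a(l)+Cl^{-\Delta}\qquad(n\ge l\ge8).$$
So $a$ is bounded above and $\limsup a\le\liminf a$. By Lemma 7, it converges to a finite limit.

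Substituting this and $\mu_N\le CN^s$ in (4.2) proves (4.4). Lemma 9 at $t=0$ then gives the bound on $\langle M^2\rangle_N$. ∎

## 5. Proof of Theorem 1

We first compare the ring with the chain.

**Lemma 11.** *For $|x|\le N/2$ we have $G_N(x)\le C(1+|x|)^{-2\Delta}$. Let $A\subset[-N/8,N/8]$ consist of an even number $n$ of sites at mutual distances at least $\ell\ge1$. Then*
$$\big|\langle\sigma_A\rangle_N-\langle\sigma_A\rangle\big|\le CN^{-2\Delta}\ell^{-(n-2)\Delta}.$$

*Proof.* Proposition 10 gives $\sum_xG_N(x)\le CN^\alpha$. By (M), $G_N\le CN^{-2\Delta}$ at ring distances at least $N/8$.

Let $a,b\in[-N/8,N/8]$. If $x,y\in\Lambda$ and $|x-y|>3N/4$, then $x$ and $y$ are at ring distance at least $N/8$ from both $a$ and $b$. So (4.1) gives
$$\sum_{x,y\in\Lambda}G_N(x-a)D_{xy}G_N(y-b)\le CN^{-2s+2\alpha}+CN^{2\Delta-4\Delta}\le CN^{-2\Delta}.$$
Similarly, (2.3) gives
$$\sum_{x\in\Lambda,\,y\notin\Lambda}G(x-a)J(x-y)G(y-b)\le CN^{-2\Delta}\sum_{x\in\Lambda}\frac{G(x-a)}{\operatorname{dist}(x,\Lambda^c)^{\alpha}}\le CN^{-2\Delta}.$$

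We compare both states with the free state on $\Lambda$. The ring is obtained from it by turning on the couplings $D_{xy}$. The chain is obtained by turning on the couplings between $\Lambda$ and $\Lambda^c$. Integrate (2.1) along these two interpolations, and bound the intermediate correlations using (G). This yields
$$\big|\langle\sigma_A\rangle_N-\langle\sigma_A\rangle\big|\le CN^{-2\Delta}\sum_{a\ne b\in A}\big(\langle\sigma_{A\setminus\{a,b\}}\rangle_N+\langle\sigma_{A\setminus\{a,b\}}\rangle\big).$$
The case $n=2$ proves the bound on $G_N$ at distances up to $N/8$. The general case then follows from (N). ∎

Fix a scaling limit $(S_n)$, and let $L\to\infty$ along its defining sequence. Set
$$m=2\lfloor L\rfloor+1,\qquad N=2\lceil L\log L\rceil .$$
Since $s<1$, (4.4) gives $\Gamma(N,m)\to1$.

Relabel the ring by $j\in\Lambda$ so that the first arc is $\{|j|\le L\}$. Up to sign, the midpoints are given by (4.3) with $\varphi_j=\pi j/N$, and we use these representatives. Since $r_N^2\sim N/\pi$ and $\tau\sim\pi L/N$,
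$$|u_j|\ge c\sqrt L\,(1+|j|/L)\quad(j\in\Lambda),\qquad u_j=\sqrt L\,\big((1,j/L)+o(1)\big)\quad(|j|=O(L)).\tag{5.1}$$

**Step 1: smeared spins.** Consider real functions $F$ on $\mathbb R^2\setminus\{0\}$ such that $F(\lambda u)=|\lambda|^{-2s}F(u)$ for all $\lambda\ne0$, and $\|F\|:=\sup_{|u|=1}|F(u)|<\infty$. Put
$$\sigma(F)=\sum_{j\in\Lambda}F(u_j)\sigma_j .$$
By (5.1), $|F(u_j)|\le C\|F\|L^{-s}(1+|j|/L)^{-2s}$. By Lemma 11, the sum of the spins in a block of length at most $L$ has $L^2$-norm at most $CL^s$. Sum over blocks, using (G) and $2s>1$, and then apply (N). This gives
$$\langle\sigma(F)^{2k}\rangle_N\le C_k\|F\|^{2k}.\tag{5.2}$$

**Step 2: invariance in law.** We claim that, for every continuous $F$ of this kind,
$$\langle e^{i\sigma(F)}\rangle_N-\langle e^{i\sigma(F\circ\theta)}\rangle_N\to0 .\tag{5.3}$$
By (5.2) and Weierstrass approximation, it suffices to prove (5.3) for the possibly discontinuous functions
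$$F(p,q)=\begin{cases}|p|^{-2s}\,\Pi_1(q/p),&|q|\le|p|,\\ |q|^{-2s}\,\Pi_2(p/q),&|q|>|p|,\end{cases}$$
where $\Pi_1$ and $\Pi_2$ are polynomials.

For such $F$ there are finitely supported real sequences $g,g'$, independent of $L$, with
$$\sigma(F)=(g\mid h_+)+(g'\mid h_-),\qquad\sigma(F\circ\theta)=(g'\mid h_+)+(g\mid h_-).$$
Take $g_1=(g-g')/2$ and $g_2=(g+g')/2$ in Lemma 4. Then $\sigma(F)=Y+X$ and $\sigma(F\circ\theta)=Y-X$.

By (3.8), the entire functions
$$z\mapsto\langle e^{zX+iY}\rangle_N-\langle e^{-zX+iY}\rangle_N$$
are locally bounded, uniformly in $L$. By (3.9), they tend to zero for every real $z$. By Vitali's theorem they also tend to zero at $z=i$. This is (5.3).

Apply (5.3) to all real multiples of $F$. It shows that any subsequential limit laws of $\sigma(F)$ and $\sigma(F\circ\theta)$ coincide. By (5.2), the differences of their moments tend to zero. Polarisation then gives, for continuous $F_1,\dots,F_n$,
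$$\Big\langle\prod_i\sigma(F_i)\Big\rangle_N-\Big\langle\prod_i\sigma(F_i\circ\theta)\Big\rangle_N\to0 .\tag{5.4}$$

**Step 3: covariance under inversion.** Let $f_1,\dots,f_n\in C_c(\mathbb R\setminus\{0\})$ have disjoint supports, and put $F_i(p,q)=|p|^{-2s}f_i(q/p)$. Then $F_i\circ\theta$ arises in the same way from $f_i^*(x)=|x|^{-2s}f_i(1/x)$.

By (4.3) and (5.1), $F_i(u_j)=L^{-s}(f_i(j/L)+o(1))$ uniformly in $j$. It vanishes unless $j/L$ lies within $o(1)$ of the support of $f_i$.

Since $N/L\to\infty$, Lemma 11 lets us replace ring correlations by chain correlations in (5.4). Since $s+\Delta=1$, both terms are then Riemann sums. We obtain
$$\int S_n(x)\prod_if_i(x_i)\,dx=\int S_n(x)\prod_if_i^*(x_i)\,dx .$$
Change variables on the right and use the continuity of $S_n$. The result is
$$S_n(x_1,\dots,x_n)=\prod_i|x_i|^{-2\Delta}\,S_n(1/x_1,\dots,1/x_n).$$
This is (1.1) for $\gamma(x)=1/x$.

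**Step 4: the full group.** For $\lambda>0$, the family $\lambda^{n\Delta}S_n(\lambda\,\cdot)$ is also a scaling limit, along the sequence $\lambda L$. Applying Step 3 to it shows that $S_n$ satisfies (1.1) for $\gamma(x)=\lambda^2/x$.

Composing two such inversions gives every dilation. The restriction $x_i\ne0$ is removed by continuity. With Lemma 3, this gives all affine maps. Every other Möbius map has the form $x\mapsto b'+c'/(x-d')$, so (1.1) holds in general.

Finally, by Lemma 3, every sequence $L\to\infty$ has a subsequence with a strictly positive scaling limit. So (1.1) implies the convergence of the ratios in Theorem 1. ∎

## 6. Proof of Theorem 2

Keep $\beta=\beta_c$, and consider the finite-range couplings $\beta J_r$, where
$$J_r=(J-r^{-2s})_+,\qquad\dot J_r(x):=\partial_rJ_r(x)=2s\,r^{-2s-1}\mathbf 1_{0<|x|<r}\qquad(r\ge1).$$
Let $G_r\le G$ be the two-point function of this model on $\mathbb Z$. Write $\chi_r=\sum_xG_r(x)$, which is finite because the model is one-dimensional and has finite range. Let $f_R(x)=e^{-|x|/R}$.

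The idea is that the normalised fourth cumulant must grow with $r$ whenever it is small. The following lemma supplies the rate of growth.

**Lemma 12.** *For every $\alpha'<\alpha$ there are $A,r_0\ge1$ such that, for $r\ge r_0$ and $R\ge Ar$,*
$$\beta\,\dot J_r*G_r*f_R\ge\frac{\alpha'}r\,f_R .$$

*Proof.* Put $\zeta(r)=\sum_x(J-J_r)(x)$. As $r\to\infty$,
$$\zeta(r)\sim\frac{4s}\alpha r^{-\alpha},\qquad-\zeta'(r)=\sum_x\dot J_r(x)\sim\frac\alpha r\,\zeta(r).$$

We first bound $\chi_r$ from below. In a finite interval, let $\bar\chi_r$ be the largest row sum of the matrix of two-point functions. By (2.1), $\partial_r\bar\chi_r\le-\beta\zeta'(r)\bar\chi_r^2$ for almost every $r$. Integrate, and let the interval grow. For $r'>r$ this gives
$$\chi_r^{-1}-\chi_{r'}^{-1}\le\beta\zeta(r).$$
By (G) and (2.3), $\chi_{r'}\uparrow\sum_xG(x)=\infty$ as $r'\to\infty$. Therefore
$$\beta\,\zeta(r)\,\chi_r\ge1 .\tag{6.1}$$

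Next we show that $G_r$ is concentrated on scale $r$. Let $V=[-l,l]$, where $l=\lceil A_0r\rceil$ and $A_0\ge2$. By (2.3),
$$\sum_{x\in V,\,y\notin V}G_r(x)\,\beta J_r(x-y)\le C(A_0r)^{-2\Delta}\sum_{1\le k<r}k^{1-2s}\le CA_0^{-2\Delta}.$$
Fix $A_0$ so that this is at most $1/2$. Only sites $|y|\le2l$ contribute. Summing (SL) over $z$ and iterating gives
$$\sum_{|z|>2lk}G_r(z)\le2^{-k}\chi_r .$$
So for every $\delta>0$ we have $\sum_zG_r(z)e^{-|z|/R}\ge(1-\delta)\chi_r$ once $R/r$ is large enough.

Since $f_R(x-y)\ge e^{-|y|/R}f_R(x)$, it follows that
$$\beta\,\dot J_r*G_r*f_R\ge e^{-r/R}(1-\delta)\,\beta\,|\zeta'(r)|\,\chi_r\,f_R .$$
Now use (6.1) and $|\zeta'(r)|\sim\alpha\zeta(r)/r$. ∎

Let $U(r,R)=-\kappa_4(X_R)$, computed in the model with couplings $\beta J_r$. By (U), it is nondecreasing in both arguments and is bounded by its value in the critical chain. Also $U\ge-\kappa_4(\sigma_0)=2$.

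**Lemma 13.** *There is $c_0>0$ such that $U(r,\lambda R)\ge c_0\lambda\,U(r,R)$ for all $\lambda\ge2$ and $r,R\ge1$.*

*Proof.* For $y=(0,y_2,y_3,y_4)$, put $\psi_y(x)=\sum_i|x+y_i|$. By translation invariance and (U),
$$U(r,R)=\sum_y\big|\kappa(\sigma_0,\sigma_{y_2},\sigma_{y_3},\sigma_{y_4})\big|\sum_xe^{-\psi_y(x)/R}.$$
Let $\psi_*=\min_x\psi_y(x)$. The function $\psi_y$ is $4$-Lipschitz and satisfies $\psi_y(x)\ge(\psi_*+|x|)/2$. Hence
$$\sum_xe^{-\psi_y(x)/R}\le CRe^{-\psi_*/(2R)},\qquad\sum_xe^{-\psi_y(x)/(\lambda R)}\ge c\lambda Re^{-\psi_*/(2R)} .$$
Compare the two sums term by term in $y$. ∎

Assume now that $\alpha>1/2$. Then $1+4\alpha>4s$, so we can choose $\alpha''<\alpha'<\alpha$ with $1+4\alpha''>4s$. This is the only use of the assumption.

Take $A$ and $r_0$ from Lemma 12. Choose $\lambda\ge2$, then $B\ge2$, then $\eta>0$, so that
$$c_0\lambda^{1+4\alpha''}\ge\lambda^{4s},\qquad2e^{-(B-1)/2}(2\lambda)^{4s}\le\alpha'-\alpha'',\qquad3\beta e^{2B}\lambda^{2s}\sqrt\eta\le\alpha'-\alpha''.\tag{6.2}$$
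Define $g(r)=r^{-4s}U(r,Ar)$.

**Proposition 14.** *For $r\ge r_0$,*
$$\max\{g(\lambda r),\,g(2\lambda r)\}\ge\min\{g(r),\,\eta\}.$$

*Proof.* Suppose this fails. Put $R=A\lambda r$, $X=X_R$ and $u(\rho)=U(\rho,R)$ for $r\le\rho\le\lambda r$. The inequalities $g(\lambda r)<\eta$ and $g(2\lambda r)<g(r)$, together with monotonicity, give
$$u(\rho)\le\eta(\lambda\rho)^{4s},\qquad U(\rho,2R)\le(2\lambda)^{4s}u(\rho).\tag{6.3}$$

Work in the model with couplings $\beta J_\rho$, and put $q(x)=-\kappa(X,X,X,\sigma_x)\ge0$. Then $\sum_xf_R(x)q(x)=u(\rho)$. Odd cumulants vanish, so
$$-\frac{\partial\kappa_4(X)}{\partial K_{xy}}=4q(x)\kappa(X,\sigma_y)+4q(y)\kappa(X,\sigma_x)-\kappa(X,X,X,X,\sigma_x,\sigma_y).$$
By (U), this is nonnegative for each pair $\{x,y\}$. In a lower bound we may therefore keep only the pairs inside $I=[-BR,BR]$.

Do this in finite volume, integrate in $\rho$, and pass to infinite volume by bounded convergence. For $r\le\rho'\le\lambda r$ we get
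$$u(\rho')\ge u(r)+\int_r^{\rho'}\big(T_1(\rho)-T_2(\rho)\big)\,d\rho ,$$
where
$$T_1=4\beta\sum_{x,y\in I}q(x)\dot J_\rho(x-y)\,(G_\rho*f_R)(y),\qquad T_2=\frac\beta2\sum_{x,y\in I}\dot J_\rho(x-y)\,\kappa(X,X,X,X,\sigma_x,\sigma_y).$$

*The term $T_1$.* If $|x|\le(B-1)R$, every $y$ with $\dot J_\rho(x-y)\ne0$ lies in $I$, so Lemma 12 applies. If $|x|>(B-1)R$, then $f_R(x)\le e^{-(B-1)/2}f_{2R}(x)$. Using (U), (6.3) and (6.2), we obtain
$$T_1\ge\frac{4\alpha'}\rho\sum_{|x|\le(B-1)R}f_R(x)q(x)\ge\frac{4\alpha'}\rho\Big(u(\rho)-e^{-(B-1)/2}U(\rho,2R)\Big)\ge\frac{2\alpha'+2\alpha''}\rho\,u(\rho).$$

*The term $T_2$.* Sixth cumulants are nonnegative, and $f_R\ge e^{-B}$ on $I$. So (2.2), (6.3) and (6.2) give
$$T_2\le\beta\rho^{-2s-1}e^{2B}\kappa_6(X)\le6\beta e^{2B}\rho^{-2s-1}u(\rho)^{3/2}\le\frac{2\alpha'-2\alpha''}\rho\,u(\rho).$$

Hence $u(\rho')\ge u(r)+\int_r^{\rho'}4\alpha''u(\rho)\,d\rho/\rho$. By Grönwall's argument, $u(\lambda r)\ge\lambda^{4\alpha''}u(r)$. Lemma 13 and (6.2) now give
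$$U(\lambda r,A\lambda r)\ge\lambda^{4\alpha''}U(r,\lambda Ar)\ge\lambda^{4s}U(r,Ar).$$
This says that $g(\lambda r)\ge g(r)$, a contradiction. ∎

Iterating Proposition 14 produces scales $r_0<r_1<\cdots$ with $r_{i+1}/r_i\in\{\lambda,2\lambda\}$ and $g(r_i)\ge\min\{g(r_0),\eta\}>0$. For $Ar_i\le R\le Ar_{i+1}$, the critical chain therefore satisfies
$$-\kappa_4(X_R)\ge U(r_i,Ar_i)\ge cR^{4s}.\tag{6.4}$$
Since $-\kappa_4(X_R)\ge2$, the bound $-\kappa_4(X_R)\geq cR^{4s}$ extends to all $R\ge1$. By (2.3), $\langle X_R^2\rangle\le CR^{2s}$. This proves the first assertion of Theorem 2.

Finally, let $L\to\infty$ along a sequence defining a scaling limit. By (2.3), $S_2^L(x,y)\le C|x-y|^{-2\Delta}$, which is locally integrable. By (N), $S_4^L$ is bounded by the corresponding Wick sum. Dominated convergence gives
$$L^{-4s}\kappa_4(X_L)\longrightarrow\int_{\mathbb R^4}\Big(S_4-\sum_{\text{pairings}}S_2S_2\Big)(x)\,\prod_{i=1}^4e^{-|x_i|}\,dx .$$
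By (6.4) the limit is strictly negative, so Wick's rule fails. ∎
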